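\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}

\begin{document}

\title[Quotients of finite index]{Quotients of finite index and non-realizable spaces of orderings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we characterize the subgroups of finite index that define quotient spaces of an arbitrary space of orderings. The necessary conditions of G\l adki and Marshall turn out to be sufficient, with no assumption on the stability index, the fans or the connected components. For index two we give an explicit criterion in terms of four-element fans. For infinite index the conditions are not sufficient, even for the field $\Q(x)$. As an application we find a quotient of index two of the space of orderings of $\R(x,y)$ that is not isomorphic, nor even elementarily equivalent, to the space of orderings of any field. This answers Marshall's realization problem in the negative. A countable profinite example is also given.
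\end{abstract}

\maketitle

\section{Introduction and notation}

Marshall's spaces of orderings axiomatize the reduced theory of quadratic forms over formally real fields. Our general reference is \cite{M3}. Let $X$ be a nonempty set and $G$ a subgroup of $\{\pm1\}^X$ that contains $-1$ and separates points. We regard $X$ as a subset of the compact character group $\chi(G)$. We write $D(a,b)$ for the set of $c\in G$ that agree, at each point of $X$, with $a$ or with $b$. Then $(X,G)$, or simply $X$, is a space of orderings if:
\begin{enumerate}
\item[(A1)] every $\xi\in\chi(G)$ such that $\xi(-1)=-1$ and $D(a,b)\subseteq\ker\xi$ for all $a,b\in\ker\xi$ belongs to $X$;
\item[(A2)] if $b\in D(a_1,c)$ and $c\in D(a_2,a_3)$, then $b\in D(d,a_3)$ for some $d\in D(a_1,a_2)$.
\end{enumerate}
In this case $X$ is closed in $\chi(G)$. We denote by $H(a_1,\dots,a_n)$ the set of points where all $a_i$ equal $1$. For $Y\subseteq X$, we denote by $Y^\perp$ the group of elements equal to $1$ on $Y$, and by $Y^k$ the set of products of $k$ not necessarily distinct elements of $Y$. For $\delta\in\chi(G)$ we put $X_\delta=X\cap\delta X$. A subspace is a nonempty intersection $Y$ of sets $H(a)$, and $(Y,G/Y^\perp)$ is then a space of orderings. A finite set generates a finite subspace.

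A four-element fan is a set of four distinct points with product $1$. Two points are connected if they coincide or lie in a common four-element fan, and the classes of this equivalence relation are the (connected) components. The chain length of $X$ is the supremum of the lengths $k$ of chains $H(a_0)\subsetneq\dots\subsetneq H(a_k)$. For general fans, the stability index, direct sums and group extensions see \cite{M3}. We use the following facts from \cite[Sections 4.1 and 4.2]{M3}.
\begin{enumerate}
\item[(S1)] Direct sums of spaces of orderings are spaces of orderings. If $\delta\neq1$ and $\delta X=X$, then $(X,G)$ is a group extension of $(X|_{\ker\delta},\ker\delta)$, and one of these pairs is a space of orderings if and only if the other is.
\item[(S2)] A finite space is the direct sum of its components. A finite connected space $X$ with $|X|>1$ satisfies $\delta X=X$ for some $\delta\ne1$.
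\item[(S3)] A space of finite chain length is obtained from one-element spaces by finitely many direct sums and group extensions.
\end{enumerate}

Forms are tuples $\phi=(a_1,\dots,a_n)$ of elements of $G$. Isometry $\cong$ means equality of the dimensions and of the signatures $\sum a_i(\sigma)$, $\sigma\in X$. We call $\psi$ a subform of $\phi$ if $\phi\cong\psi\oplus\theta$ for some possibly empty $\theta$. The value set $D(\phi)$ consists of the $a$ for which $(a)$ is a subform of $\phi$. A form is isotropic if it has the same signatures as a form of smaller dimension. For nonempty forms the following hold \cite[Sections 2.2 and 2.4]{M3}.
\begin{enumerate}
\item[(F1)] $D(k\times\phi)=D(\phi)$ for $k\geq1$, and $D(\phi\oplus\psi)$ is the union of the sets $D(c,d)$ with $c\in D(\phi)$, $d\in D(\psi)$.
\item[(F2)] For $n\ge2$, the form $\phi_1\oplus\dots\oplus\phi_n$ is isotropic if and only if $(c_1,\dots,c_n)$ is isotropic for some $c_j\in D(\phi_j)$.
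\item[(F3)] The Pfister form $((a_1,\dots,a_n))=\bigotimes(1,a_i)$ has value set $H(a_1,\dots,a_n)^\perp$.
\end{enumerate}

Let $G_0$ be a proper subgroup of $G$ containing $-1$, and let $X_0=X|_{G_0}$. The quotient structure $(X_0,G_0)$ is called a quotient space when it is a space of orderings \cite{M-1}. If $Y$ is a subspace with $Y^\perp\subseteq G_0$, we abbreviate $(Y|_{G_0},G_0/Y^\perp)$ to $Y_0$. Put
$$\Gamma=\chi(G/G_0),\qquad S=\Gamma\cap X^4.$$
Write each $\gamma\in S\setminus\{1\}$ as a shortest product of elements of $X$. The subspace $C$ generated by the components of all the factors is the \emph{core}. It does not depend on the products chosen \cite[Remark 5.3]{GM}.

G\l adki and Marshall proved that if $X_0$ is a space of orderings, then $S$ generates $\Gamma$ topologically and $C_0$ is a space of orderings \cite[Theorem 5.2]{GM}. They asked whether the converse is true. For finite index they established it in two cases: spaces with no infinite fans and finitely many non-singleton components, and the space of orderings of $\Q(x)$ \cite[Theorems 5.4 and 5.5]{GM}. The latter space is also treated in \cite{GJ1,GJ2}. For index two they found more explicit necessary conditions, whose sufficiency remained open already in stability index two.

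Their motivation was the realization problem. A proper preordering $T$ of a field $K$ gives a space of orderings $(X_T,G_T)$, where $X_T$ is the set of orderings containing $T$ and $G_T=K^*/T^*$. We call a space \emph{realizable} if it is isomorphic to one of these. Finite spaces are realizable \cite{C}, and so are their direct limits \cite{AM}. Whether all spaces are realizable is a question as old as the theory. It is stated as open in \cite{GJ1,GM}; see also \cite{RM}. We know of no earlier counterexample.

In Section 2 we prove the converse for every subgroup of finite index in every space of orderings. In Section 3 we deduce an explicit criterion for index two, which settles both questions on that case raised in \cite{GM}.

In Section 4 we identify two orderings of $\R(x,y)$ and obtain a space of orderings that is not realizable. Section 5 contains a second such space, which is profinite and does not depend on Sections 2 and 3. It answers the question in \cite[Remark 5.6]{GM}. In Section 6 we show that the converse fails for infinite index. The Appendix proves the version of Marshall's isotropy theorem on which Section 2 rests.

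\section{Quotients of finite index}

We first record that distinct components are independent.

\begin{lemma}\label{indep}
Let $W$ be a union of components of a space of orderings $X$. If $\sigma_1,\dots,\sigma_n\in X$ have product $1$, then the $\sigma_i$ that lie in $W$ have product $1$.
\end{lemma}

\begin{proof}
The subspace generated by the $\sigma_i$ is finite. By (S2) it is the direct sum of its own components, and each of these lies in $W$ or is disjoint from $W$.
\end{proof}

\begin{theorem}\label{main}
Let $(X,G)$ be any space of orderings and $G_0$ a proper subgroup of finite index containing $-1$. The following are equivalent:
\begin{enumerate}
\item $(X_0,G_0)$ is a space of orderings.
\item $S$ generates $\Gamma$, and the quotient structure $C_0$ of the core is a space of orderings.
\item There is a finite set $F\subseteq X$ with $F^\perp\subseteq G_0$ such that $Y_0$ is a space of orderings for every finite subspace $Y\supseteq F$.
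\end{enumerate}
If these conditions hold, any finite $F$ with $F^\perp\subseteq G_0$ can be used in (3).
\end{theorem}

\begin{proof}
If $Y\subseteq Z$ are subspaces with $Y^\perp\subseteq G_0$, then $Y_0$ is cut out of $Z_0$ by the elements of $Y^\perp$. So $Y_0$ is a space of orderings whenever $Z_0$ is. This proves the last assertion. Note also that if $F^\perp\subseteq G_0$, then membership of an element $g$ in $G_0$ depends only on $g|_F$.

(1) $\Rightarrow$ (2) is \cite[Theorem 5.2]{GM}.

(2) $\Rightarrow$ (3). Choose generators of $\Gamma$ in $S\setminus\{1\}$, write them as shortest products, and let $F$ be the set of factors. Then $F^\perp\subseteq G_0$. Let $Y\supseteq F$ be a finite subspace, and let $Y'$ be the union of the components of $Y$ that meet $F$. This is a subspace of $C$, so $Y'_0$ is a space of orderings. Since membership in $G_0$ is decided on $F$, the structure $Y_0$ is the direct sum of $Y'_0$ and the remaining components of $Y$.

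(3) $\Rightarrow$ (1). Both axioms will follow from one statement.

\smallskip
Claim: Let $\phi,\psi$ be nonempty forms with entries in $G_0$, and let $b\in G_0$ be a value of $\phi\oplus\psi$ in the space $Y_0$ for every finite subspace $Y\supseteq F$. Then, in $(X,G)$, we have $b\in D(c,d)$ for some $c\in D(\phi)\cap G_0$ and $d\in D(\psi)\cap G_0$.
\smallskip

For each $Y$, (F1) in $Y_0$ gives $c,d\in G_0$ such that, on $Y$, we have $c\in D(\phi)$, $d\in D(\psi)$, and $(c,d,-b)$ is isotropic. There are only finitely many possibilities for $(c|_F,d|_F)$, and one of them can be used for all $Y$. Otherwise each would be excluded by some $Y$, and all would be excluded by the finite subspace that these $Y$ generate. Apply Theorem \ref{iso} to $\phi$, $\psi$, $(-b)$, prescribing on $F$ these signs and those of $-b$. We obtain $c,d\in G$ with the same three properties on $X$. They agree on $F$ with elements of $G_0$, so they lie in $G_0$. This proves the Claim.

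Suppose $a_1,a_2,a_3,b,c\in G_0$ satisfy the hypothesis of (A2). Then $b$ is a value of $(a_1,a_2)\oplus(a_3)$ in each $Y_0$, and the Claim gives the conclusion of (A2) in $G_0$.

Now let $\xi\in\chi(G_0)$ satisfy the hypothesis of (A1) in $(X_0,G_0)$, and put $P=\ker\xi$. We show by induction on $m$ that
$$G_0\cap H(a_1,\dots,a_m)^\perp\subseteq P\qquad\text{for all }a_1,\dots,a_m\in P.$$
For $m=0$ the left side is $\{1\}$. Let $m\ge1$, let $b$ belong to the left side, and put $\pi=((a_1,\dots,a_{m-1}))$. By (F3), $b$ is a value of $\pi\oplus a_m\pi$ in each $Y_0$. By the Claim, $b\in D(c,a_md)$ with $c,d\in D(\pi)\cap G_0$. By (F3) and induction, $c,d\in P$. Hence $b\in P$.

As $-1\notin P$, all the sets $H(a_1,\dots,a_m)$ with $a_i\in P$ are nonempty. By compactness some $\sigma\in X$ is trivial on $P$, and then $\sigma|_{G_0}=\xi$.
\end{proof}

\section{Quotients of index two}

Let $G_0=\ker\gamma$, where $\gamma\ne1$ and $\gamma(-1)=1$. If $\gamma\notin X^4$, then $X_0$ is not a space of orderings, by Theorem \ref{main}. So fix a shortest presentation $\gamma=\sigma_1\cdots\sigma_k$, $k\in\{2,4\}$, and put $F=\{\sigma_1,\dots,\sigma_k\}$.

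If $V$ is a four-element fan, then $V^2$ is a group of order four. We call $V$ \emph{detached} from a point $\tau\in X$ if $\tau\alpha\notin X$ for all $\alpha\in V^2\setminus\{1\}$. Equivalently, $V\cup\{\tau\}$ is a subspace with five elements. In particular, $V$ is detached from every point outside its component.

\begin{theorem}\label{two}
Let $(X,G)$ be any space of orderings.

(i) If $k=2$, then $X_0$ fails to be a space of orderings if and only if there are both a four-element fan through $\sigma_1$ detached from $\sigma_2$ and a four-element fan through $\sigma_2$ detached from $\sigma_1$.

(ii) If $k=4$, then $X_0$ is a space of orderings if and only if $F$ can be split into two pairs with the following property. For each $\sigma\in F$, with partner $\sigma'$, every four-element fan through $\sigma$ that is detached from some member of the other pair lies in $X_{\sigma\sigma'}$.
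\end{theorem}

\begin{proof}
Denote by $(*)$ the asserted condition for $X_0$ to be a space of orderings. Detachedness and inclusion in $X_{\sigma\sigma'}$ can be tested in any subspace containing $F$ and the fan. A failure of $(*)$ is witnessed by at most three fans. Thus $(*)$ holds in $X$ if and only if it holds in all finite subspaces containing $F$. By Theorem \ref{main} we may assume that $X$ is finite, and we argue by induction on $|X|$. Components disjoint from $F$ affect neither side of the equivalence, so we discard them.

Case 1: $X$ is connected. Choose $\delta\ne1$ with $\delta X=X$. If $\gamma=\delta$, then $k=2$, no fan through $\sigma_1$ is detached from $\sigma_2$, and $X_0$ is a space of orderings by (S1). Otherwise put $X'=X|_{\ker\delta}$. The restriction of $\gamma$ to $\ker\delta$ is nontrivial, and its presentation is still shortest because $\delta X^2=X^2$. By (S1), $X_0$ is a space of orderings if and only if the corresponding quotient structure of $X'$ is.

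A four-element fan $V$ with $\delta\in V^2$ is detached from no point. The other four-element fans through $\sigma_i$ restrict to four-element fans of $X'$, and every four-element fan through the image of $\sigma_i$ arises in this way. A character lies in $X$ exactly when its restriction lies in $X'$. Hence $(*)$ holds in $X$ if and only if it holds in $X'$, and induction applies.

Case 2: $X$ is not connected. We show that both sides are equivalent to:
\begin{enumerate}
\item[$(**)$] if $k=2$, one of $\{\sigma_1\}$, $\{\sigma_2\}$ is a component; if $k=4$, then after renumbering $X_{\sigma_1\sigma_2}$ and $X_{\sigma_3\sigma_4}$ are unions of components.
\end{enumerate}
Observe that
\begin{equation}\label{disj}
X_\mu\cap X_\nu=\emptyset\quad\text{whenever $k=4$ and $\mu\nu=\gamma$},
\end{equation}
since a common point $\tau$ would give $\gamma=(\tau\mu)(\tau\nu)\in X^2$.

Clearly $(**)$ implies $(*)$, and for $k=2$ the converse is clear too. Let $k=4$, assume $(*)$ for the pairs $\{\sigma_1,\sigma_2\}$, $\{\sigma_3,\sigma_4\}$, and let $Z$ be a component. As $\emptyset\ne Z\cap F\ne F$, there is $\sigma\in Z\cap F$ such that some member of the other pair lies outside $Z$. All four-element fans through $\sigma$ are detached from that member, so $Z\subseteq X_{\sigma\sigma'}$. Together with \eqref{disj} this gives $(**)$.

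Assume $(**)$. If $k=2$, then $X$ is the direct sum of a singleton and a space $Z$, and $X_0\cong Z$. If $k=4$, put $\mu=\sigma_1\sigma_2$ and $\nu=\sigma_3\sigma_4$. Then $X$ is the direct sum of $X_\mu$ and $X_\nu$. Its restriction to $\ker\mu\cap\ker\nu$ is the direct sum of $X_\mu|_{\ker\mu}$ and $X_\nu|_{\ker\nu}$, a space of orderings by (S1). The set $X_0$ is invariant under $\mu|_{G_0}=\nu|_{G_0}$, so it is a group extension of this space.

Finally assume that $X_0$ is a space of orderings. Here we follow the method of \cite[Theorem 2.8]{GM}. If all components are singletons, then $(**)$ holds, so let $|X|\geq5$. No proper nonempty subset of $F$ has product $1$ or $\gamma$. By Lemma \ref{indep}, $\gamma$ is therefore not a product of points of a single component. So each component of $X$ maps injectively into a component of $X_0$. The preimage $A$ of a component of $X_0$ is thus a union of components, and it meets $F$. By Lemma \ref{indep} in $X_0$, the product of $A\cap F$ is $1$ or $\gamma$. Hence $F\subseteq A$, and $X_0$ is connected.

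By (S2), $X_0$ is invariant under a nontrivial character of $G_0$. Its two extensions $\mu,\nu$ to $G$ satisfy $\mu\nu=\gamma$ and $X=X_\mu\cup X_\nu$. Each of $X_\mu$, $X_\nu$ has even cardinality, and lies in one component if it has at least four points. We may assume that $|X_\nu|\ge4$. Let $Z$ be the component containing $X_\nu$, so that $\emptyset\neq X\setminus Z\subseteq X_\mu$.

If $X_\mu\cap Z=\emptyset$, then $Z=X_\nu$ and $X\setminus Z=X_\mu$. So $\nu\in Z^2$ and $\mu\in(X\setminus Z)^2$. By Lemma \ref{indep}, $\nu$ is the product of $Z\cap F$. As $\nu(-1)=1$, this forces $k=4$ and $|Z\cap F|=2$, and $(**)$ holds.

If $X_\mu$ meets $Z$, then $|X_\mu|=2$ and $X\setminus Z$ is a singleton. For $k=2$ this is $(**)$. For $k=4$, \eqref{disj} shows that $|Z|=|X_\nu|+1$ is odd, contrary to (S2).
\end{proof}

The necessary conditions of \cite[Theorem 2.8]{GM} amount to the following: $\gamma\in X^4$, and $(**)$ holds unless $F$ lies in one component $Z$. In the latter case, if there are no infinite fans, then $Z=X_\delta$ for some $\delta\ne1$ \cite[Theorem 4.6.1]{M3}. If moreover $\gamma Z\ne Z$, then \cite[Remark 2.10]{GM} imposes the same conditions on $Z|_{\ker\delta}$, and so on recursively.

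\begin{cor}
(i) If the stability index is at most two, the conditions of \cite[Theorem 2.8]{GM} are sufficient. (ii) If there are no infinite fans, the recursive conditions of \cite[Remark 2.10]{GM} are sufficient.
\end{cor}

\begin{proof}
In any space, $(**)$ implies $(*)$. So suppose that $F\subseteq Z=X_\delta$.

(i) Every four-element fan $V\subseteq Z$ has $\delta\in V^2$, since otherwise $V\cup\delta V$ is a fan with eight elements. So $V$ is detached from no point of $Z$, and $(*)$ holds.

(ii) By Theorem \ref{main} and (S1), a step of the recursion does not change whether the quotient structure is a space of orderings. After $n$ steps, the fibre over the image of $\sigma_1$ is a fan in $X$ with $2^n$ elements. These fans increase, so if the recursion did not stop, the closure of their union would be an infinite fan. When it stops, either $\gamma Z=Z$ or $(**)$ holds, and in both cases we have a quotient space.
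\end{proof}

\section{The space of orderings of $\R(x,y)$}

We begin with a property of realizable spaces. Call a pair $(\sigma,\sigma')\in X\times X$ \emph{tied} if there are $\tau,\rho\in X_{\sigma\sigma'}$ such that neither $\sigma\tau\rho$ nor $\sigma'\tau\rho$ lies in $X$. Consider the condition:
\begin{enumerate}
\item[(R)] if $(\omega,\omega_0)$ and $(\omega,\omega_1)$ lie in the closure of the set of tied pairs, then $\omega\omega_0\omega_1\in X$.
\end{enumerate}

For an ordering $\sigma$ of a field $K$ and $a\in K$, put $\lambda_\sigma(a)=\sup\{q\in\Q:q<_\sigma a\}$. We regard it as a point of the circle $\R\cup\{\infty\}$, so that $\lambda_\sigma$ is the real place of $\sigma$. Write $\sigma\approx\tau$ if $\lambda_\sigma=\lambda_\tau$. The next lemma is classical (see \cite{L}), and such properties are the basis of the abstract theory of real places of Gondard and Marshall \cite{GoM}. We include the short proof.

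\begin{lemma}\label{places}
Let $T$ be a proper preordering of $K$.
\begin{enumerate}
\item[(i)] The equivalence relation $\approx$ is closed in $X_T\times X_T$.
\item[(ii)] If $\sigma\approx\tau\approx\rho$ in $X_T$, then $\sigma\tau\rho\in X_T$.
\item[(iii)] If $\sigma_0\sigma_1\sigma_2\sigma_3=1$ in $X_T$, then $\sigma_0\approx\sigma_i$ for some $i\in\{1,2,3\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The conditions $q<_\sigma a$ and $a<_\sigma q$ are open in $\sigma$, so each map $\sigma\mapsto\lambda_\sigma(a)$ is continuous.

(ii) Put $\xi=\sigma\tau\rho$. It suffices to show that $\xi(a)=1$ implies $\xi(1+a)=1$. This is clear if $a$ is positive at all three orderings. Otherwise $a$ takes both signs, so $\lambda_\sigma(a)$ is $0$ or $\infty$. In the first case $1+a$ is positive at all three orderings. In the second it has the sign of $a$ at each.

(iii) Suppose not, and choose $a_i$ with $\lambda_{\sigma_0}(a_i)\ne\lambda_{\sigma_i}(a_i)$. Inverting $a_i$ if necessary and applying a rational affine map, we can arrange that $|a_i|<1/2$ at $\sigma_0$ and $|a_i|>1$ at $\sigma_i$. Then $1-a_1^2-a_2^2-a_3^2$ is positive at $\sigma_0$ and negative at $\sigma_1,\sigma_2,\sigma_3$, a contradiction.
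\end{proof}

Elementary equivalence of spaces of orderings refers to the groups $G$ with the constant $-1$ and the relation $c\in D(a,b)$, that is, to the associated reduced special groups.

\begin{theorem}\label{obstruction}
A space of orderings that is realizable, or elementarily equivalent to a realizable space, satisfies {\rm(R)}.
\end{theorem}

\begin{proof}
Let $(\sigma,\sigma')$ be tied in $X_T$, with witnesses $\tau,\rho$, and put $\delta=\sigma\sigma'$. Suppose $\sigma\not\approx\sigma'$. Lemma \ref{places}(iii), applied to $\sigma,\sigma',\tau,\tau\delta$, gives $\sigma\approx\tau\delta^i$ for some $i$. Similarly $\sigma\approx\rho\delta^j$ for some $j$. By (ii), $\sigma\tau\rho\delta^{i+j}\in X_T$, contrary to the choice of $\tau$ and $\rho$. So the members of a tied pair have the same real place, and (R) follows from (i) and (ii).

Now let $(X,G)$ be elementarily equivalent to $(X_T,G_T)$. By the Keisler--Shelah theorem \cite[Theorem 6.1.15]{CK}, $G$ and $G_T$ have isomorphic ultrapowers. In $G_T$ the relation $c\in D(a,b)$ means $c\in Ta+Tb$, so an ultrapower of $G_T$ is the group attached to the corresponding ultrapower of $(K,T)$. Thus for some ultrapower $G^*$ of $G$, the set $X^*$ of characters satisfying the hypothesis of (A1) is a realizable space.

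A family $(\xi_i)$ of characters of $G$ defines a character of $G^*$. By \L o\'s's theorem, this character lies in $X^*$ if and only if almost all $\xi_i$ lie in $X$. In particular, a family of tied pairs defines a tied pair. Write $\xi^*$ for the character defined by the constant family $\xi$. Suppose $(\omega,\omega')$ is a limit of tied pairs, and let finitely many elements of $G^*$ be given. For each index $i$, choose a tied pair that agrees with $(\omega,\omega')$ on their $i$-th coordinates. The resulting tied pair agrees with $(\omega^*,\omega'^*)$ on the given elements, so $(\omega^*,\omega'^*)$ is a limit of tied pairs. Under the hypothesis of (R) we therefore get $(\omega\omega_0\omega_1)^*\in X^*$, and hence $\omega\omega_0\omega_1\in X$.
\end{proof}

For the rest of this section $(X,G)$ is the space of all orderings of $K=\R(x,y)$. The series $f_1=e^x$ and $f_2=-e^x$ are transcendental over $\R(x)$, so $y\mapsto f_i$ embeds $K$ in $\R((x))$. Let $\sigma_i^+$ and $\sigma_i^-$ be the induced orderings with $x>0$ and $x<0$, respectively. The signs of $x$ and $y$ distinguish these four orderings. Put $\gamma=\sigma_1^+\sigma_2^+$. Then $G_0=\ker\gamma$ consists of the classes of those $g\in K^*$ for which
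$$g(t,e^t)\,g(t,-e^t)>0\quad\text{for all sufficiently small }t>0.$$

\begin{theorem}\label{Rxy}
The pair $(X_0,G_0)$ is a space of orderings. It is not isomorphic, and not elementarily equivalent, to any realizable space.
\end{theorem}

\begin{proof}
Claim 1: No four-element fan contains any of the $\sigma_i^\pm$. Suppose $V$ is such a fan. By Br\"ocker's trivialization theorem \cite{B}, \cite[Chapter 12]{L}, there is a valuation ring $B$ of $K$, convex for all members of $V$, on whose residue field they induce at most two orderings. In particular $B\ne K$. The ring $B$ contains the convex hull of $\Q$ for $\sigma_i^\pm$, which is the discrete valuation ring $K\cap\R[[x]]$ given by the $i$-th embedding. So $B$ equals this ring. Its residue field is $\R$, so by the Baer--Krull theorem it is convex for only two orderings, a contradiction.

By Claim 1 and Theorem \ref{two}(i), $X_0$ is a space of orderings. We denote restriction to $G_0$ by a bar. For $\xi\in\chi(G)$ we have $\overline\xi\in X_0$ if and only if $\xi\in X$ or $\xi\gamma\in X$.

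Claim 2: For $i=1,2$, the pair $(\overline{\sigma_i^+},\overline{\sigma_i^-})$ is a limit of tied pairs of $X_0$. Fix $n\geq1$, let $p_n$ be the truncation of $f_i$ modulo $x^n$, and put $z=(y-p_n)/x^n$. Then $K=\R(z)(x)\subseteq\R(z)((x))$. For $j=0,1,2$, order $\R(z)$ by making $z-j$ a positive infinitesimal. Define orderings $\alpha_j^\pm$ of $K$ by giving a series with leading term $h(z)x^m$ the sign of $(\pm1)^mh(z)$. The product $\alpha_j^+\alpha_j^-$ does not depend on $j$. Hence each $\alpha_j^\pm$ lies in a four-element fan, and so differs from $\sigma_1^+$ and $\sigma_2^+$.

Let $\xi=\alpha_0^\pm\alpha_1^+\alpha_2^+$. It takes the value $1$ at $z-\frac32$ and at $\frac12-z$, whose sum is $-1$. So $\xi\notin X$. If $\xi\gamma=\omega\in X$, then Lemma \ref{indep}, applied to the components $\{\sigma_1^+\}$ and $\{\sigma_2^+\}$, gives both $\omega=\sigma_1^+$ and $\omega=\sigma_2^+$, which is absurd. Thus $\overline\xi\notin X_0$, and $(\overline{\alpha_0^+},\overline{\alpha_0^-})$ is tied.

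Let $0\ne g\in\R[x,y]$, and let $cx^m$ be the leading term of $g(x,f_i)$. We have $g(x,p_n+zx^n)\equiv g(x,f_i)$ modulo $x^n$. So for $n>m$ the sign of $g$ at $\alpha_0^\pm$ equals its sign at $\sigma_i^\pm$. Letting $n\to\infty$ proves Claim 2.

Since $\overline{\sigma_1^+}=\overline{\sigma_2^+}$, condition (R) in $X_0$ would imply that $\sigma_1^+\sigma_1^-\sigma_2^-$ or $\sigma_2^+\sigma_1^-\sigma_2^-$ lies in $X$. Either possibility contradicts Claim 1. So (R) fails, and Theorem \ref{obstruction} applies.
\end{proof}

\section{A profinite example}

We recall how profinite spaces arise \cite[Theorem 4.3]{M-1}.

\begin{lemma}\label{limit}
Let $-1\in G\subseteq\{\pm1\}^X$ be a group that separates points, and suppose $X$ is closed in $\chi(G)$. If each finite subset of $G$ lies in a subgroup $L$ such that $(X|_L,L)$ is a finite space of orderings, then $(X,G)$ is a profinite space of orderings.
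\end{lemma}

\begin{proof}
Each instance of (A2) can be verified in one such $L$. A character satisfying the hypothesis of (A1) restricts to a point of each $X|_L$, so it lies in the closure of $X$.
\end{proof}

\begin{theorem}\label{prof}
There is a profinite space of orderings $(X,G)$, with $X$ and $G$ countable, that is not elementarily equivalent to any realizable space.
\end{theorem}

\begin{proof}
Let $E=\{0,1,2\}\times\{\pm1\}$, with the group of all functions $(j,\epsilon)\mapsto a(j)$ and $(j,\epsilon)\mapsto\epsilon a(j)$, where $a:\{0,1,2\}\to\{\pm1\}$. This is a group extension of the direct sum of three singletons. Let $X$ consist of three points $\omega,\omega_0,\omega_1$ and disjoint copies $E_n$ of $E$, $n\geq1$. For $N\geq0$, let $L_N$ be the group of functions $g:X\to\{\pm1\}$ such that $g|_{E_n}$ belongs to the group of $E$ for $n\le N$, and
$$g((j,1)_n)=g(\omega),\qquad g((j,-1)_n)=g(\omega_{n\bmod2})\qquad\text{for }n>N.$$
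These groups increase with $N$. Let $G$ be their union.

The structure $(X|_{L_N},L_N)$ is the direct sum of $\{\omega\},\{\omega_0\},\{\omega_1\},E_1,\dots,E_N$. In $\chi(G)$ we have $(j,1)_n\to\omega$, $(j,-1)_{2n}\to\omega_0$ and $(j,-1)_{2n+1}\to\omega_1$, so $X$ is compact. By Lemma \ref{limit}, it is a profinite space of orderings.

Restriction to $L_n$ shows that the pair $((0,1)_n,(0,-1)_n)$ is tied, with witnesses $(1,1)_n$ and $(2,1)_n$. So $(\omega,\omega_0)$ and $(\omega,\omega_1)$ are limits of tied pairs. Restriction to $L_0$ shows that $\omega\omega_0\omega_1\notin X$. Thus (R) fails, and Theorem \ref{obstruction} applies.
\end{proof}

\begin{rem}
The proof of Lemma \ref{places} does not use commutativity. So the spaces in Theorems \ref{Rxy} and \ref{prof} are not isomorphic to subspaces of the space of orderings of a skew field either.
\end{rem}

\section{General quotients}

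The assumption of finite index cannot be removed from the implication (2) $\Rightarrow$ (1) of Theorem \ref{main}. In this section $(X,G)$ is the space of orderings of $\Q(x)$, as described in \cite[Section 3]{GM}. The group $G$ has a basis consisting of $-1$ and the monic irreducible polynomials $p$ with a real root. Let $\delta_p$ be the character dual to $p$ in this basis. Each ordering has a centre in $[-\infty,\infty]$, namely the position of $x$ relative to $\Q$. A real root $r$ of $p$ is the centre of two orderings $\sigma_r^\pm$, and $\sigma_r^-\sigma_r^+=\delta_p$. Every other point is the centre of one ordering. The orderings centred at the roots of $p$ form a union of components.

\begin{theorem}
Let $G_0$ be generated by $-1$, $x$ and the monic irreducible polynomials having a negative real root. Then $S$ generates $\Gamma$ topologically and $C_0$ is a space of orderings, but $X_0$ is not a space of orderings.
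\end{theorem}

\begin{proof}
Let $P$ be the set of basis polynomials all of whose real roots are positive. The characters $\delta_p$, $p\in P$, lie in $S$ and have common kernel $G_0$. So $S$ generates $\Gamma$ topologically.

Claim 1: $C=H(x)$. Let $W$ be the set of orderings centred at roots of members of $P$. Let $\gamma=\tau_1\cdots\tau_k\in S\setminus\{1\}$ be a shortest product. Evaluate $\gamma$ at the elements $x-q\in G_0$, for rational $q\le0$. This shows that, among the $\tau_i$ with $x<0$, each centre occurs an even number of times. Next evaluate $\gamma$ at $-1$ and at the elements $x^2-s^2\in G_0$, where $s>0$ is irrational, $s^2\in\Q$, and $\pm s$ are not centres of any $\tau_i$. This gives the same conclusion for the $\tau_i$ with $x>0$. Hence $\gamma$ is a product of distinct characters $\delta_p$. As $\gamma$ is trivial on $G_0$, all these $p$ lie in $P$, so $\gamma$ is a product of points of $W$. By Lemma \ref{indep}, the $\tau_i$ outside $W$ have product $1$, so there are none. Thus $C\subseteq H(x)$. On the other hand, $C$ is closed and contains $\sigma_q^\pm$ for all rational $q>0$, and these orderings are dense in $H(x)$.

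Claim 2: $C_0$ is a space of orderings. We adapt the construction of \cite[Theorem 1]{GJ1} and \cite[Lemma 3.1]{GM}. The group $G_0|_C$ is generated by $-1$ and the basis polynomials having real roots of both signs. Let $A$ be a finite set of such polynomials, with positive roots $r_1<\dots<r_m$. Choose irrational numbers $s_i$ with $s_i^2\in\Q$ and
$$0<s_0<r_1<s_1<\dots<r_m<s_m.$$
These points cut $(0,\infty)$ into $2m+2$ intervals. Let $L\subseteq G_0|_C$ be generated by $-1$, $A$ and the $x^2-s_i^2$. It consists of all sign functions on these intervals that, for each $p\in A$, change sign at all or at none of the positive roots of $p$. So $C|_L$ is a direct sum. The two outer intervals are singleton summands, and for each $p\in A$ the intervals adjacent to its roots form a group extension of a direct sum of singletons. Now apply Lemma \ref{limit}.

Claim 3: (A2) fails in $X_0$. Put $\ell=2x+3$, and consider the elements
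$$a_1=\ell\,(x^2-2),\quad a_2=\ell\,(x^2-3),\quad a_3=1,\quad b=x,\quad c=\ell x$$
of $G_0$. The element $c$ is negative only on $(-\frac32,0)$, where $a_2<0$. So $c\in D(a_2,a_3)$. The signs of $b$ and $c$ differ only for $x<-\frac32$, where $b$ and $a_1$ are both negative. So $b\in D(a_1,c)$. If $d\in G_0$ and $b\in D(d,a_3)$, then $d$ is negative wherever $x<0$. It therefore involves no basis polynomial with a negative root, and $d\in\{-1,x\}$. But every element of $D(a_1,a_2)$ is negative near $1$ and positive near $2$.
\end{proof}

\section{Appendix: Isotropy with prescribed signs}

Marshall's isotropy theorem \cite{M0} and its extension to systems of forms \cite{M2} reduce questions about value sets to finite subspaces. Section 2 requires, in addition, control of the signs at finitely many points. The plan of the proof below is Marshall's: pass to a minimal counterexample, bound its chain length, and apply (S3). For the last step compare also \cite[Lemma 4]{AT}. Throughout, $(X,G)$ is a space of orderings.

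\begin{lemma}\label{common}
Two subforms $\psi,\psi'$ of a form $\theta$ have a common subform of dimension at least $e=\dim\psi+\dim\psi'-\dim\theta$.
\end{lemma}

\begin{proof}
We may assume $e>0$. Write $\theta\cong\psi\oplus\eta\cong\psi'\oplus\eta'$. Then $\psi\oplus-\psi'$ has the same signatures as $\eta'\oplus-\eta$, whose dimension is smaller by $2e$. By (F2), $\psi$ and $\psi'$ have a common value. Split it off from $\psi$, $\psi'$ and $\theta$, and use induction on $e$.
\end{proof}

\begin{lemma}\label{retract}
Suppose $X$ has finite chain length, and let $F\subseteq X$ and $A\subseteq G$ be finite. There are a finite subspace $Y\supseteq F$ and a map $r:X\to Y$, fixing $F$ pointwise, such that $g\circ r\in G$ for all $g\in G$ and $a\circ r=a$ for all $a\in A$.
\end{lemma}

\begin{proof}
We use induction on the construction in (S3). Singletons are trivial, and in a direct sum we treat each summand separately. For a group extension, write $G=G'\times M$ and $X=X'\times\chi(M)$. Choose finite sets $A'\subseteq G'$, $F'\subseteq X'$ and finite subgroups $M_1\subseteq M$, $\Delta\subseteq\chi(M)$ with $A\subseteq A'\times M_1$ and $F\subseteq F'\times\Delta$. Enlarge $M_1$ so that the restriction map $\Delta\to\chi(M_1)$ is injective, and then enlarge $\Delta$ so that it is bijective. Now $M=M_1\times\Delta^\perp$. For $\eta\in\chi(M)$, let $s(\eta)$ be the element of $\Delta$ that agrees with $\eta$ on $M_1$.

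Induction gives $Y'$ and $r'$ for $F'$ and $A'$. Put $Y=Y'\times\Delta$ and $r(\sigma,\eta)=(r'(\sigma),s(\eta))$. If $g=g'm_1m_2$ with $g'\in G'$, $m_1\in M_1$ and $m_2\in\Delta^\perp$, then $g\circ r=(g'\circ r')m_1$. The required properties follow.
\end{proof}

Fix nonempty forms $\phi_1,\dots,\phi_n$ with $n\ge2$, a finite set $F\subseteq X$, and functions $\epsilon_1,\dots,\epsilon_n:F\to\{\pm1\}$. A \emph{solution} on a subspace $Y$ is a tuple $c_1,\dots,c_n\in G$ such that, in the space $(Y,G/Y^\perp)$, the form $(c_1,\dots,c_n)$ is isotropic and
$$c_j\in D(\phi_j),\qquad c_j=\epsilon_j\text{ on }F\cap Y\qquad(1\le j\le n).$$

\begin{theorem}\label{iso}
If there is a solution on every finite subspace containing $F$, then there is a solution on $X$.
\end{theorem}

\begin{proof}
Solutions restrict to subspaces, so every finite subspace has one. Suppose $X$ has none. A solution on $Y$ is witnessed by finitely many isometries on $Y$ between forms with entries in $G$. The corresponding equalities of signatures hold on an open set $U\supseteq Y$, and we may remove $F\setminus Y$ from $U$. The same tuple is then a solution on every subspace contained in $U$. By compactness, the intersection of a chain of subspaces without solutions is again a subspace without solutions. By Zorn's lemma there is a minimal one. Replacing $X$ by it, and $F$ by its intersection with $F$, we may assume that every proper subspace has a solution.

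\smallskip
Claim: $X$ has finite chain length.
\smallskip

Put $N=n|F|+\sum_j\dim\phi_j$, and suppose $H(a_0)\subsetneq\dots\subsetneq H(a_k)$ with $2k>N$. We may take $a_0=-1$ and $a_k=1$. Put $b_i=a_{i-1}a_i$ and $\beta_i=(1,b_i)$ for $1\le i\le k$. At each point exactly one $b_i$ is negative, so
$$\beta:=\beta_1\oplus\dots\oplus\beta_k\cong(2k-1)\times(1)\oplus(-1).$$
Each $H(b_i)$ is a proper subspace, and so has a solution $c_{i1},\dots,c_{in}$. Define
$$\psi_j=c_{1j}\beta_1\oplus\dots\oplus c_{kj}\beta_k,\qquad\psi=\psi_1\oplus\dots\oplus\psi_n.$$
The signature of $\beta_i$ vanishes outside $H(b_i)$. Hence an isometry on $H(b_i)$ becomes an isometry on $X$ after tensoring with $\beta_i$. Summing over $i$, we obtain:
\begin{enumerate}
\item[(a)] $\psi_j$ is a subform of $\beta\otimes\phi_j\cong(2k-1)\times\phi_j\oplus-\phi_j$;
\item[(b)] $\psi\cong\bigoplus_i\beta_i\otimes(c_{i1},\dots,c_{in})$ has the same signatures as a form $\theta$ of dimension $2k(n-2)$.
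\end{enumerate}

Let $\sigma\in F$. If $b_i(\sigma)=1$, both entries of $c_{ij}\beta_i$ have the sign $\epsilon_j(\sigma)$ at $\sigma$. For the remaining $i$, exactly one entry does. So, deleting at most $|F|$ entries of $\psi_j$, we get a form $\psi_j'$ all of whose entries, and hence all of whose values, agree with $\epsilon_j$ on $F$. By (a) and Lemma \ref{common}, $\psi_j'$ and $(2k-1)\times\phi_j$ have a common subform $\psi_j''$ with
$$\dim\psi_j''\ge2k-|F|-\dim\phi_j>0.$$
Every value of $\psi_j''$ agrees with $\epsilon_j$ on $F$, and lies in $D(\phi_j)$ by (F1).

Put $\psi''=\bigoplus_j\psi_j''$. Then $\psi\cong\psi''\oplus\eta$ with $e:=\dim\eta\le N<2k$. By (b), $\psi''$ has the same signatures as $\theta\oplus-\eta$, and
$$\dim(\theta\oplus-\eta)=2kn-4k+e<2kn-e=\dim\psi''.$$
So $\psi''$ is isotropic. By (F2) there are $c_j\in D(\psi_j'')$ with $(c_1,\dots,c_n)$ isotropic. This is a solution on $X$, a contradiction. The Claim follows.

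Apply Lemma \ref{retract}, taking for $A$ the set of entries of the $\phi_j$, and let $c_1,\dots,c_n$ be a solution on the resulting finite subspace $Y$. Composition with $r$ carries isometries on $Y$ to isometries on $X$. It fixes the forms $\phi_j$ and preserves values on $F$. Hence $c_1\circ r,\dots,c_n\circ r$ is a solution on $X$, a contradiction.
\end{proof}

\end{document}
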